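\documentclass[reqno,centertags,11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\MM}{\mathfrak M}
\newcommand{\m}{\mathsf m}
\newcommand{\pe}{\mathsf e}
\newcommand{\pq}{\mathsf q}
\newcommand{\spec}{\operatorname{sp}}

\begin{document}
\title[A noncommutative bilinear ergodic theorem]{A noncommutative bilinear ergodic theorem along quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha,\beta$ be commuting trace-preserving automorphisms of a semifinite von Neumann algebra, and let $P$ be a quadratic polynomial with integer coefficients. We prove that the averages $\frac1N\sum_{n\le N}\alpha^n(x)\beta^{P(n)}(y)$ converge in $L_2$ and almost uniformly for all bounded $x,y\in L_2$, and we identify the limit. This extends the theorem of Furstenberg and Weiss, and the quadratic case of the theorem of Krause, Mirek and Tao, to von Neumann algebras. We also show that for general pairs of polynomials of distinct degrees even weak convergence fails.
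\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be an invertible measure-preserving transformation of a probability space. Bourgain \cite{Bo88,Bo89} proved that Birkhoff's theorem persists along polynomial times, and in \cite{Bo90} he proved a pointwise theorem for bilinear averages with linear iterates. The simplest averages that are both bilinear and polynomial are
\[
\frac1N\sum_{n=1}^N T^nf\cdot T^{n^2}g .
\]
Furstenberg and Weiss \cite{FW} showed that they converge in norm. Their almost everywhere convergence, a case of a question of Bergelson \cite{Be}, was proved by Krause, Mirek and Tao \cite{KMT}, with any polynomial of degree at least two in place of $n^2$. Their proof combines the inverse theorem of Peluse and Prendiville \cite{PP} with the multiplier theorem of Ionescu and Wainger \cite{IW}. For commuting transformations and polynomials of distinct degrees, norm convergence is due to Chu, Frantzikinakis and Host \cite{CFH}, and pointwise convergence to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}.

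In von Neumann algebras, the theory for a single operator is now well developed. Birkhoff's theorem was extended by Lance \cite{La}, Yeadon \cite{Ye}, and Junge and Xu \cite{JX}. Chen, Hong and Wang \cite{CHW} began the study of arithmetic averages with a maximal inequality along powers for $p>\frac{1+\sqrt5}2$. Hong and Wang \cite{HW} treated the primes, and Hong, Li, Ricard and Wang \cite{HLRW} obtained Bourgain's polynomial theorem for all $p>1$. Products of operators behave differently. Austin, Eisner and Tao \cite{AET} proved that the averages of $\gamma^n(x)\gamma^{2n}(y)$ converge in norm when $\gamma$ is an ergodic automorphism of a finite von Neumann algebra. They also showed that convergence can fail with one more factor, and that recurrence can fail already for three-term progressions. Polynomial iterates were considered under additional hypotheses in \cite{KK}. For general systems we know of no earlier convergence result for the Furstenberg--Weiss averages, even in norm. The classical proofs apply the van der Corput inequality repeatedly and reorder the factors each time, which is impossible for operators.

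Let $\N$ be a von Neumann algebra with a normal faithful semifinite trace $\tau$, let $\alpha,\beta$ be commuting trace-preserving automorphisms of $\N$, and let $P\in\Z[n]$ have degree two. Put
\[
A_N(x,y):=\frac1N\sum_{n=1}^N\alpha^n(x)\,\beta^{P(n)}(y).
\]
Let $\E^\alpha_Q$ and $\E^\beta_Q$ be the mean ergodic projections onto the fixed points of $\alpha^Q$ and $\beta^Q$, and put $\Lambda_Q(x,y):=A_Q(\E^\alpha_Qx,\E^\beta_Qy)$. Our main result is the following.

\begin{theorem}\label{main}
{\rm(i)} If $x,y\in L_2(\N)\cap\N$, then $\Lambda(x,y):=\lim_{m}\Lambda_{m!}(x,y)$ exists in $L_2(\N)$, and $A_N(x,y)$ converges to $\Lambda(x,y)$ in $L_2(\N)$ and almost uniformly.

{\rm(ii)} Let $2<p,q<\infty$ and $\frac1r=\frac1p+\frac1q$. If $x\in L_p(\N)$ and $y\in L_q(\N)$, then $A_N(x,y)$ converges in $L_r(\N)$ and bilaterally almost uniformly.
\end{theorem}

The two notions of pointwise convergence are recalled in the next section. No ergodicity or asymptotic commutativity is assumed. If $\tau(1)=1$ and all nonzero powers of $\alpha$ and $\beta$ are ergodic, the limit is $\tau(x)\tau(y)$. The formula for the limit also gives a noncommutative case of the polynomial Szemer\'edi theorem \cite{BL}, with the lower bound that Frantzikinakis and Kra \cite{FK} found for measure spaces.

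\begin{corollary}\label{rec}
Let $\tau(1)=1$, let $\gamma$ be a trace-preserving automorphism, and let $x\in\N_+$ and $\epsilon>0$. Then
\[
\Re\,\tau\big(x\,\gamma^n(x)\,\gamma^{n^2}(x)\big)>\tau(x)^3-\epsilon
\]
for all $n$ in a set of positive lower density.
\end{corollary}

With $2n$ in place of $n^2$, the left side can be negative for every $n\neq0$ \cite{AET}. Our last result shows that the theorems of \cite{CFH,KMPWW} do not extend in full, even for two factors. So some restriction on the degrees is necessary in Theorem \ref{main}.

\begin{theorem}\label{counter}
Let $d,d'\ge10$. There are a finite von Neumann algebra, commuting trace-preserving automorphisms $\alpha,\beta$ and unitaries $x,y$ such that $\frac1N\sum_{n\le N}\alpha^{n^d}(x)\beta^{n^{d'}}(y)$ does not converge weakly in $L_2$. When $d=d'$, one can take $\beta=\alpha^2$.
\end{theorem}

The proof of Theorem \ref{main} follows the plan of the bilinear circle method of \cite{KMT}, but its main estimates need different proofs.

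The first is a bilinear Weyl inequality for operators, which replaces the inverse theorems of \cite{PP,PPS}. We apply the van der Corput inequality only once, and we keep only the pairs $n,n'$ with $P(n)\equiv P(n')$ modulo a product of many primes. The differences $P(n')-P(n)$ then occur with high multiplicity, and the Cauchy--Schwarz inequality reduces the problem to scalar Weyl sums. This use of congruences is adapted from the work of Croot, Mao, Pohoata, Sheffer and Yip \cite{CMPSY} on Sidon sets of squares.

The second is a maximal inequality with a gain on the major arcs. In \cite{KMT} it comes from a pointwise metric entropy argument, which has no direct analogue for operators (compare the discussion in \cite{HLRW}). We approximate ergodic averages by differences of increasing sequences, and we treat increasing sequences by triangular truncation. We also need an operator-valued estimate of Ionescu--Wainger type, for which we include a short proof.

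\begin{remark}
We do not know whether Theorem \ref{main} holds when $\deg P\ge3$. The multiplicity just mentioned is special to degree two, while the construction behind Theorem \ref{counter} does not apply when one of the iterates is linear. We also leave open the case $\min(p,q)\le2$ of part (ii).
\end{remark}

Section \ref{pre} contains background and the multiplier estimate. The Weyl inequality is proved in Section \ref{sweyl}, and the maximal inequality in Section \ref{smax}. Theorem \ref{main} and Corollary \ref{rec} are proved in Section \ref{smain}, and Theorem \ref{counter} in Section \ref{scounter}.

\medskip
\textbf{Notation:} Absorbing $P(0)$ into $y$, we write $P(n)=an^2+bn$ with $a\ne0$. The positive constants $C,c$ may change at each occurrence. They may depend on $P$ and on fixed smooth functions, but never on the algebra, its trace or the automorphisms. We write $X\lesssim Y$ for $X\le CY$. We put $e(\theta)=e^{2\pi i\theta}$ and $\hat K(\theta)=\int K(t)e(t\theta)\,dt$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. For a sequence $(f_k)_{k\ge1}$ we set $f_0=0$ and $df_k=f_k-f_{k-1}$. Finally,
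\[
\delta(R):=\exp(-\log R/\log\log R)\quad(R\ge16),\qquad \delta(R):=1\quad(R<16).
\]

\section{Preliminaries}\label{pre}

\subsection{Noncommutative $L_p$ spaces}
We refer to \cite{PX} for these spaces. We work in the $*$-algebra $\D:=L_2(\N)\cap\N$, and we write
\[
[x]:=\max(\|x\|_2,\|x\|_{18}),\qquad \Phi(x):=\|x\|_2^2+\|x\|_{18}^{18}.
\]
Thus $\|x\|_p\le[x]$ and $\|x\|_p^p\le\Phi(x)$ for $2\le p\le18$. Rows and columns over $\N$ are regarded as elements of a matrix algebra $M_K(\N)$ with trace $\mathrm{Tr}\otimes\tau$, on which automorphisms act entrywise. For $1<p<\infty$, the space $L_p(\N)$ is UMD, and triangular truncation is bounded on $L_p(M_K(\N))$ uniformly in $K$. Clarkson's inequality gives
\begin{equation}\label{cotype}
\sum_k\|u_k\|_p^p\le\max_\pm\Big\|\sum_k\pm u_k\Big\|_p^p,\qquad 2\le p<\infty .
\end{equation}
The next lemma is the Mikhlin theorem for UMD spaces (see \cite{HNVW} for $\R$ and \cite{Bl} for $\Z$), combined with transference \cite{CW}. Put $\|\varphi\|_{\rm Mik}=\sup(|\varphi(\theta)|+|\theta\varphi'(\theta)|)$, with the supremum over $\R$ or over $[-\frac12,\frac12]$ respectively.

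\begin{lemma}\label{mik}
Let $1<p<\infty$ and let $G$ be $\R$ or $\Z$. Let $(\sigma_t)_{t\in G}$ be a strongly continuous group of isometries of a closed subspace of $L_p(\N)$. For $K\in L_1(G)$, the operator $\int_GK(t)\sigma_t\,dt$ has norm at most $C_p\|\hat K\|_{\rm Mik}$.
\end{lemma}

\subsection{Maximal norms and almost uniform convergence}
A sequence $(f_k)$ tends to $0$ \emph{almost uniformly} if for every $\epsilon>0$ there is a projection $\pe$ with $\tau(1-\pe)<\epsilon$ and $\|f_k\pe\|_\infty\to0$. For \emph{bilateral} almost uniform convergence one asks only that $\|\pe f_k\pe\|_\infty\to0$.

For finite families $G=(G_k)\subset\N_+$ and $f=(f_k)\subset\N$, define
\begin{gather*}
\m(G):=\inf\{t+\tau(Z):\ t\ge0,\ Z\in L_1(\N)_+,\ G_k\le t+Z\text{ for all }k\},\\
\|f\|_*:=\m\big((f_k^*f_k)_k\big)^{1/2}.
\end{gather*}
For infinite families, take the supremum over finite subfamilies. The functional $\m$ is monotone and subadditive, so $\|\cdot\|_*^2$ is subadditive over unions of families. The inequality $|f+g|^2\le(1+s)|f|^2+(1+s^{-1})|g|^2$ shows that $\|\cdot\|_*$ is a seminorm. Clearly
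\[
\|f\|_*\le\sup_k\|f_k\|_\infty,\qquad\|f\|_*^2\le\sum_k\|f_k\|_2^2,\qquad\|(u_kf_kv)_k\|_*\le\|f\|_*
\]
for contractions $u_k$ and $v$. Since $G_k\le\sum_j|dG_j|$, we also have
\begin{equation}\label{sob}
\|f\|_*^2\le\sum_k\big(\|f_k^*\,df_k\|_1+\|f_{k-1}^*\,df_k\|_1\big).
\end{equation}
By the duality in \cite[Proposition 2.1]{JX},
\begin{equation}\label{dual}
\m(G)\le\sup\Big\{\sum_k\tau(z_kG_k):\ z_k\ge0,\ \sum_kz_k\le1\Big\}.
\end{equation}

\begin{lemma}\label{au}
{\rm(i)} Let $f$ be a finite family of contractions with $\|f\|_*<\eta\le2$. There is a projection $\pq$ with $\tau(\pq)\le\eta$ such that $\|f_k(1-\pq)\|_\infty^2\le3\eta$ and $f_k^*f_k\le6\eta+2\pq$ for all $k$.

{\rm(ii)} A bounded sequence $(f_k)$ tends to $0$ almost uniformly if and only if $\|(f_k)_{k\ge K}\|_*\to0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
For (i), choose $t,Z$ with $f_k^*f_k\le t+Z$ and $t+\tau(Z)\le\eta^2$. Take $\pq=1_{(\eta,\infty)}(Z)$, and use $|f_k|^2\le2|f_k(1-\pq)|^2+2|f_k\pq|^2$.

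The last inequality also gives the ``only if'' part of (ii). Conversely, suppose that the $f_k$ are contractions and $\|(f_k)_{k\ge K}\|_*<\eta$. Apply (i) to the finite subfamilies, and let $h$ be a weak$^*$ limit point of the projections $1-\pq$. Then $\pe=1_{[1/2,1]}(h)$ satisfies $\tau(1-\pe)\le2\eta$ and $\|f_k\pe\|_\infty^2\le12\eta$ for all $k\ge K$. Now intersect these projections along a summable sequence of values of $\eta$.
\end{proof}

\subsection{Exponential sums and spectra}
We use the following forms of the lemmas of Weyl and Vinogradov; see \cite[Proposition 4.3 and Lemma 3.2]{GT}.

\begin{lemma}\label{wv}
There is an absolute constant $C$ such that the following hold for $K\ge2$.

{\rm(i)} If $|\sum_{0\le j<J}e(\theta_2j^2+\theta_1j)|\ge J/K$, then some $1\le q\le K^C$ satisfies $\|q\theta_i\|\le K^C/J^i$ for $i=1,2$.

{\rm(ii)} Let $N\ge K^C$ and $\epsilon\le K^{-C}$. If $\|g\theta\|\le\epsilon$ for at least $N/K$ integers $g\in[1,N]$, then some $1\le q\le K^C$ satisfies $\|q\theta\|\le K^C\epsilon/N$.
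\end{lemma}

The major arcs are the sets
\[
\MM(R,L):=\{\xi\in\T:\ \|q\xi\|\le R/L\text{ for some }1\le q\le R\}.
\]
Write $\alpha=\int_\T e(\xi)\,dE(\xi)$ on $L_2(\N)$. The \emph{multiplier} $\varphi$ is the operator $\int\varphi\,dE$. Smooth multipliers are absolutely convergent series in the powers of $\alpha$, so they preserve $\D$. Let $\spec_\alpha(x)$ be the support of the spectral measure of $x$. On $\D$ this is the Arveson spectrum, so
\[
\spec_\alpha(x^*)=-\spec_\alpha(x),\qquad\spec_\alpha(xx')\subset\spec_\alpha(x)+\spec_\alpha(x').
\]

\subsection{Multipliers near rational frequencies}
Let $l\ge l_0$, where $l_0$ is a large constant, and put
\[
R_l=2^{l^{3/2}},\qquad Q_l=\prod_{\mathfrak p\le2^{l/2}}\mathfrak p^{\,l^2},\qquad D_l=2^{\lfloor2^l/100\rfloor},\qquad\varepsilon_l=D_l^{-20},
\]
where $\mathfrak p$ runs over primes. Let $\Sigma_l\subset\T$ consist of the fractions with reduced denominator $q_0q_1\cdots q_r$, where $q_0\mid Q_l$, $0\le r\le2\sqrt l$, and $q_1,\dots,q_r\le R_l$ are powers of distinct primes larger than $2^{l/2}$. These sets increase with $l$. The set $\Sigma_l$ contains every fraction with denominator at most $R_l$, and its own denominators are at most $D_l$.

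Let $X_l$ be the space of $x\in\D$ with $\spec_\alpha(x)\subset\Sigma_l+[-\varepsilon_l,\varepsilon_l]$. Each $x\in X_l$ splits as $x=\sum_{\rho\in\Sigma_l}x_\rho$, where $x_\rho$ has spectrum within $\varepsilon_l$ of $\rho$. We say that $x$ has \emph{width} $\varepsilon\le\varepsilon_l$ if each $x_\rho$ has spectrum within $\varepsilon$ of $\rho$. For $u\in\Z$ put $\pi_ux=\sum_\rho e(u\rho)x_\rho$. For $t\in\R$ let $\sigma_t$ act on $x_\rho$ by the multiplier $e(t(\xi-\rho))$. Then $\alpha^n=\pi_n\sigma_n$ on $X_l$.

For smooth $\varphi$ supported in $[-\varepsilon_l,\varepsilon_l]$, let $\Pi_l[\varphi]:\D\to X_l$ be the multiplier $\sum_{\rho\in\Sigma_l}\varphi(\xi-\rho)$. We fix a smooth even function $0\le\psi\le1$ that is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$.

The following lemma is of the type introduced in \cite{IW}; compare also \cite{Ta}. Its proof extracts a low-degree part by means of a noise operator, a standard device on product spaces.

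\begin{lemma}\label{iw}
Let $p\in\{2,4,\dots,18\}$.

{\rm(i)} The maps $\pi_u$ and $\sigma_t$ preserve the $L_p$ norm on $X_l$.

{\rm(ii)} If $\varphi$ is smooth and supported in $[-\varepsilon_l/2,\varepsilon_l/2]$, then for all $x\in\D$,
\[
\|\Pi_l[\varphi]x\|_p\le e^{C\sqrt l}\|\varphi\|_{\rm Mik}\|x\|_p .
\]
\end{lemma}

\begin{proof}
(i) Expand $\|x\|_p^p=\sum\tau(x_{\rho_1}^*x_{\rho_2}\cdots x_{\rho_{p-1}}^*x_{\rho_p})$. A term vanishes unless $\|\rho_1-\rho_2+\dots-\rho_p\|\le p\varepsilon_l$. Since $p\varepsilon_l<D_l^{-p}$, the alternating sum is then zero. So $\pi_u$ is isometric, and so is $\sigma_n=\alpha^n\pi_{-n}$ for $n\in\Z$. If $\hat K=\psi(\cdot/2\varepsilon_l)$, then $\sigma_tx=\sum_nK(t-n)\sigma_nx$. Hence $t\mapsto\|\sigma_tx\|_p^p$ is bounded, and its Fourier transform is supported in $[-\frac14,\frac14]$. It is constant on $\Z$, and therefore constant.

(ii) Put $\psi_l=\psi(\cdot/\varepsilon_l)$ and $z=\Pi_l[\psi_l]x$. By (i) and Lemma \ref{mik}, it suffices to prove $\|z\|_p\le e^{C\sqrt l}\|x\|_p$. Expand the product $g=zz^*z\cdots z$ of $p-1$ factors, and let $g_\rho$ be the sum of the terms whose fractions have alternating sum $\rho$. By (i),
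\begin{equation}\label{iw1}
\Big\|\sum_\rho e(u\rho)g_\rho\Big\|_{p'}=\|\pi_uz\|_p^{p-1}=\|z\|_p^{p-1},\qquad u\in\Z .
\end{equation}
Let $\omega(\rho)$ be the number of primes larger than $2^{l/2}$ in the denominator of $\rho$. For the fractions in \eqref{iw1} we have $\omega(\rho)\le2p\sqrt l$, and $\rho\in\Sigma_l$ if and only if $\omega(\rho)\le2\sqrt l$.

Given $r\in[0,1]$, choose a random residue $v$ modulo the common denominator of $\Sigma_l$ as follows. It is $0$ modulo $Q_l$. Independently for each larger prime, its component is $0$ with probability $r$ and is uniformly distributed otherwise. The expectation of $e(v\rho)$ is $r^{\omega(\rho)}$. Replace $u$ by $u+v$ in \eqref{iw1} and average. We find that the polynomial
\[
r\longmapsto\sum_\rho r^{\omega(\rho)}e(u\rho)g_\rho
\]
has $L_{p'}$ norm at most $\|z\|_p^{p-1}$ on $[0,1]$. Its degree is $O(\sqrt l)$. By Lagrange interpolation at equally spaced points, its coefficients have norm at most $e^{C\sqrt l}\|z\|_p^{p-1}$. The same bound therefore holds for $\sum_{\rho\in\Sigma_l}e(u\rho)g_\rho$.

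The separation of fractions used in (i) shows that
\[
\Pi_l[\psi_l]g=\sum_nK(n)\,\alpha^n\sum_{\rho\in\Sigma_l}e(-n\rho)g_\rho,\qquad\text{where }\hat K=\psi_l .
\]
Since $\sum_n|K(n)|\lesssim1$, we conclude that
\[
\|z\|_p^p=\tau(g^*z)=\tau\big((\Pi_l[\psi_l]g)^*x\big)\le e^{C\sqrt l}\|z\|_p^{p-1}\|x\|_p.\qedhere
\]
\end{proof}

We record three consequences of (i), for the same $p$. By averaging in $u$, both $x_\rho$ and $\sum_{Q\rho=0}x_\rho$ have $L_p$ norm at most $\|x\|_p$. The multiplier $\hat K(\xi-\rho)$ equals $\int K(t)\sigma_t\,dt$ on $X_l$, so its norm there is at most $\|K\|_1$. In particular we have Bernstein's inequality:
\begin{equation}\label{bern}
\|\sigma_tx-x\|_p\lesssim\varepsilon|t|\,\|x\|_p\qquad\text{if $x\in X_l$ has width }\varepsilon .
\end{equation}
We write $Y_l$ for the analogue of $X_l$ for $\beta$. When they act on the second argument of a bilinear map, $\pi_u$, $\sigma_t$ and $\Pi_l$ always refer to $\beta$.

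\section{A noncommutative bilinear Weyl inequality}\label{sweyl}

\begin{theorem}\label{weyl}
Let $x,y\in\D$ and $R,N\ge1$. Suppose that $\spec_\alpha(x)\cap\MM(R,N)=\emptyset$ or that $\spec_\beta(y)\cap\MM(R,N^2)=\emptyset$. Then
\begin{equation}\label{gain}
\|A_N(x,y)\|_2\lesssim\delta(R)^c\min\big\{[x][y],\ (\Phi(x)+\Phi(y))^{1/2}\big\}.
\end{equation}
\end{theorem}

Let $\mu_y$ be the spectral measure of $y$ for $\beta$. If $\|y\|_2,\|y\|_6\le1$, $J\le N$ and $K\ge2$, then
\begin{equation}\label{mass}
\Big\|\sum_{0\le j<J}\beta^{dj}y\Big\|_4\ge\frac NK\quad\Longrightarrow\quad\mu_y\Big\{\eta:\|d\eta\|\le\frac{K^4}N\Big\}\ge K^{-9}.
\end{equation}
Indeed, H\"older's inequality shows that the $L_2$ norm of the sum is at least $N/K^4$, while $|\sum_{j<J}e(dj\eta)|\le\min(N,1/(2\|d\eta\|))$.

Fix $t\ge1$. Let $Q$ be the product of the first $t$ primes that do not divide $2a$, and put $\vartheta=(8/9)^{t/4}$.

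\begin{lemma}\label{inv}
There is a constant $C_1$ with the following property. Let $x,y\in\D$ satisfy $\|x\|_4,\|y\|_2,\|y\|_6\le1$, and let $N\ge Q^{C_1}$. If $\|A_N(x,y)\|_2\ge C_1\vartheta$, then $\mu_y(\MM(Q^{C_1},N^2))\ge Q^{-C_1}$.
\end{lemma}

\begin{proof}
The constants $C$ in this proof do not depend on $C_1$. Fix an integer $g\equiv1\pmod Q$ with $1\le g\le N/Q$.

\emph{Step 1: differencing within residue classes.} Put $u_n=\alpha^n(x)\beta^{P(n)}(y)$ for $1\le n\le N$, and $u_n=0$ otherwise. The polynomial $P$ takes $\prod_{\mathfrak p\mid Q}\frac{\mathfrak p+1}2\le(2/3)^tQ$ values $r$ modulo $Q$. Let $u_n^r=u_n1_{P(n)\equiv r}$. The van der Corput inequality with step $g$ gives
\[
\Big\|\sum_nu^r_n\Big\|_2^2\le\frac{2N}Q\sum_{|h|<Q}\Big(1-\frac{|h|}Q\Big)\sum_n\tau\big((u^r_n)^*u^r_{n+gh}\big).
\]
Put $m(h,n)=P(n+gh)-P(n)=gh(2an+agh+b)$, and let
\[
\Omega=\{(h,n):\ 1\le h<Q,\ \ 1\le n\le N-gh,\ \ Q\mid m(h,n)\}.
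\]
By the Cauchy--Schwarz inequality in $r$,
\begin{equation}\label{vdc}
\|A_N(x,y)\|_2^2\le\Big(\frac23\Big)^t\Big(2+\frac{4|T|}N\Big),\qquad T:=\sum_{(h,n)\in\Omega}\Big(1-\frac hQ\Big)\tau(u_n^*u_{n+gh}).
\end{equation}
For each $\mathfrak p\mid Q$, the congruence $m(h,n)\equiv0$ has $2\mathfrak p-1$ solutions modulo $\mathfrak p$. Moreover, on $\Omega$ the integer $m(h,n)$ is a multiple of $gQ$ of size $O(gQN)$. Hence
\begin{equation}\label{count}
|\Omega|\le2^{t+1}N,\qquad|m(\Omega)|\lesssim N .
\end{equation}
Put $\gamma_n=\alpha^n\beta^{-P(n)}$, $c_h=x^*\alpha^{gh}(x)$ and $v_m=\beta^m(y)y^*$. Then $\|c_h\|_2,\|v_m\|_2\le1$, and the trace property gives
\[
\tau(u_n^*u_{n+gh})=\tau\big(\gamma_n(c_h)\,v_{m(h,n)}\big).
\]
Let $R'=Q^{C_0}$, where $C_0$ is a large constant. For $1\le q\le R'$ put
\[
\mathfrak N_q=\{(\xi,\eta)\in\T^2:\ \|q\xi\|\le R'/N,\ \|q\eta\|\le R'/N^2\},
\]
and let $\mathfrak N$ be the union of these sets. Using the joint spectral resolution of $(\alpha,\beta)$ on $L_2(\N)$, split $c_h=c_h'+c_h''$ into its parts on and off $\mathfrak N$. Split $T=T'+T''$ accordingly.

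\emph{Step 2: the part off $\mathfrak N$.} Apply the Cauchy--Schwarz inequality in $m$ and use \eqref{count}. Since $h$ and $m(h,n)$ determine $n$, the spectral theorem gives
\[
|T''|^2\lesssim N\sum_m\Big\|\sum_{\substack{(h,n)\in\Omega\\ m(h,n)=m}}\Big(1-\frac hQ\Big)\gamma_n(c_h'')\Big\|_2^2\le N\Big(|\Omega|+\sum_{h\ne h'}\sup_{\T^2\setminus\mathfrak N}|W_{h,h'}|\Big).
\]
Here
\[
W_{h,h'}(\xi,\eta)=\sum e\big(\xi(n-n')-\eta(P(n)-P(n'))\big),
\]
with the sum over all $n,n'$ such that $(h,n),(h',n')\in\Omega$ and $m(h,n)=m(h',n')$.

Sorting these pairs by $n$ modulo $Qh'$ splits them into at most $Q^2$ progressions $(n_0+Qh'j,\ n_0'+Qhj)$, $0\le j<J$, with $J\le N$. On each progression the phase is, up to a constant,
\[
-B_2\eta\,j^2+(B_0\xi-B_1\eta)\,j ,
\]
where $B_2=aQ^2(h'^2-h^2)$ and $B_0=Q(h'-h)$ are nonzero, and $B_1$ is an integer of size $O(Q^2N)$. Suppose that the sum over one progression exceeds $N/Q^4$ in modulus. Then $J\ge N/Q^4$, and Lemma \ref{wv}(i) gives $q'\le Q^C$ with
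\[
\|q'B_2\eta\|\le Q^C/N^2,\qquad\|q'(B_0\xi-B_1\eta)\|\le Q^C/N .
\]
So $q=q'|B_0B_2|\le Q^C$ satisfies $\|q\eta\|\le Q^C/N^2$ and $\|q\xi\|\le Q^C/N$. We choose $C_0$ so large that this forces $(\xi,\eta)\in\mathfrak N$. Then $|W_{h,h'}|\le N/Q^2$ off $\mathfrak N$, and so $|T''|\lesssim2^{t/2}N$.

Since $(2/3)^t2^{t/2}=\vartheta^2$, inequality \eqref{vdc} and the hypothesis now give $|T'|\ge N$ when $C_1$ is large.

\emph{Step 3: the part on $\mathfrak N$.} Split $c_h'$ into orthogonal pieces $c_{h,q}$, $q\le R'$, with joint spectrum in $\mathfrak N_q$. For fixed $h$ and $q$, the set of $n$ with $(h,n)\in\Omega$ is a union of at most $qQ$ progressions of step $qQ$. Along such a progression, $\gamma_n(c_{h,q})$ changes by $O(QR'/N)$ in $L_2$ at each step, so its total variation is $O(R')$. At each step $m(h,n)$ changes by $2ahqQg$. Summation by parts and the bound $|T'|\ge N$ therefore give integers $1\le d\le Q^C$ and $J\le N$ such that
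\[
\Big\|\sum_{0\le j<J}\beta^{dgj}y\Big\|_4\ge Q^{-C}N .
\]
There are at least $\lfloor N/Q^2\rfloor$ choices of $g$, and at least $Q^{-C}N$ of them give the same $d$. For this $d$, \eqref{mass} yields
\[
\int\#\{1\le g\le N:\ \|dg\eta\|\le Q^C/N\}\,d\mu_y(\eta)\ge Q^{-C}N .
\]
So the integrand is at least $Q^{-C}N$ on a set of $\mu_y$-measure at least $Q^{-C}$. By Lemma \ref{wv}(ii), this set lies in $\MM(Q^C,N^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
The second bound in \eqref{gain} follows from the first on dividing the trace by $\Phi(x)+\Phi(y)$. So let $[x]=[y]=1$. We may assume that $R$ is large. We may also assume $N>R$, since otherwise both sets of major arcs equal $\T$ by Dirichlet's theorem. Take $t$ maximal with $Q^{C_2}\le R$, where $C_2\ge C_1$ is a large constant. Since $\log Q\lesssim t\log(2t)$, we have $\vartheta\lesssim\delta(R)^c$. Under the hypothesis on $y$, Lemma \ref{inv} finishes the proof.

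Under the hypothesis on $x$ we use a dual function, as in \cite{PP}. Put
\[
F=A_N(x,y),\qquad\epsilon=\|F\|_2,\qquad z=\frac1N\sum_{n=1}^N\beta^{-P(n)}\big(\alpha^n(x^*)F\big).
\]
Then $\tau(z^*v)=\tau(F^*A_N(x,v))$ for every $v\in L_2(\N)$. The choice $v=y$ gives $\|z\|_2\ge\epsilon^2$, and then $v=z$ gives $\|A_N(x,z)\|_2\ge\epsilon^3$. By H\"older's inequality, $\|z\|_2,\|z\|_6,\|F\|_4\le1$.

Suppose that $\epsilon^3\ge C_1\vartheta$. By Lemma \ref{inv} there is $q\le Q^{C_1}$ such that the spectral part $v$ of $z$ on $\{\|q\eta\|\le Q^{C_1}/N^2\}$ satisfies
\[
\tau(F^*A_N(x,v))=\|v\|_2^2\ge Q^{-2C_1}.
\]
Along each progression of step $q$ in $[1,N]$, the sequence $\beta^{P(n)}(v)$ has total variation $O(Q^{C_1})$ in $L_2$. Summation by parts gives $\|\sum_{0\le j<J}\alpha^{qj}x\|_4\ge Q^{-C}N$ for some $J\le N$. By \eqref{mass} for $\alpha$, the set $\spec_\alpha(x)$ meets $\MM(Q^C,N)$. This is a contradiction when $C_2$ is large. Hence $\epsilon^3<C_1\vartheta$.
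\end{proof}

\begin{corollary}\label{mean}
For $x,y\in\D$, the averages $A_N(x,y)$ converge in $L_2(\N)$ to some $\Lambda(x,y)$. If $Q$ is any positive integer divisible by all positive integers up to $R$, then
\[
\|\Lambda(x,y)-\Lambda_Q(x,y)\|_2\lesssim\delta(R)^c[x][y].
\]
\end{corollary}

\begin{proof}
Let $x_\varepsilon$ be the image of $x$ under the multiplier $\sum_{Q\rho=0}\psi((\xi-\rho)/\varepsilon)$, and define $y_\varepsilon$ likewise. For small $\varepsilon$, the kernel of this multiplier has $\ell_1$ norm $O(1)$. When $N$ is large, Theorem \ref{weyl} applies to the pairs $(x-x_\varepsilon,y)$ and $(x_\varepsilon,y-y_\varepsilon)$. As $\varepsilon\to0$, we have $x_\varepsilon\to\E_Q^\alpha x$ and $y_\varepsilon\to\E_Q^\beta y$ in $L_2$. By periodicity, $A_N(\E^\alpha_Qx,\E^\beta_Qy)\to\Lambda_Q(x,y)$. Therefore
\[
\limsup_N\|A_N(x,y)-\Lambda_Q(x,y)\|_2\lesssim\delta(R)^c[x][y],
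\]
and both claims follow.
\end{proof}

\section{A noncommutative maximal inequality on the major arcs}\label{smax}

Fix $0\le w\in C_c^\infty(0,1)$ with $\int w=1$. Let $\tilde w\in C_c^\infty(\R)$ be the density of the image of $w(t)\,dt$ under $t\mapsto at^2$. For $N=2^k$ put
\[
U_k^Qx=\frac QN\sum_jw\Big(\frac{Qj}N\Big)\alpha^{Qj}x,\qquad V_k^Qy=\frac Q{N^2}\sum_j\tilde w\Big(\frac{Qj}{N^2}\Big)\beta^{Qj}y .
\]
This section is devoted to the following estimate.

\begin{proposition}\label{large}
Let $x,y$ be self-adjoint, with $L_2$ and $L_\infty$ norms at most $1$, and put $T_k^Q=A_Q(U_k^Qx,V_k^Qy)$. Suppose that $Q'\mid Q$ and that $Q'$ is divisible by all positive integers up to $R$. Then
\[
\big\|(T_k^Q-T_k^{Q'})_{2^k\ge Q^{10}}\big\|_*\lesssim\delta(R)^c .
\]
\end{proposition}

It suffices to treat finitely many $k$, so all sequences in this section are finite.

\subsection{Increasing sequences}
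We say that $(y_k)_{k\le K}$ is \emph{normalized increasing} if $0\le y_1\le\dots\le y_K\le1$ and $\tau(y_K)\le1$. The sequences $(y_{k-1})_k$ and $(\beta^my_k)_k$ are then normalized increasing too.

\begin{lemma}\label{incr}
Let $(y_k)$ be normalized increasing.

{\rm(i)} If $z_k\ge0$ and $\sum_kz_k\le1$, then the row $Y=(y_kz_k^{1/2})_k$ satisfies $\|Y\|_p\le C_p$ for $2\le p<\infty$.

{\rm(ii)} If $0\le Z\in\D$, then $\m((y_kZy_k)_k)\lesssim\|Z\|_2$.

{\rm(iii)} If the $f_k$ are contractions, then $\|(f_ky_k)_k\|_*+\sum_k\|f_k\,dy_k\|_1\lesssim\|f\|_*^{1/4}$.
\end{lemma}

\begin{proof}
The rows $r=((dy_j)^{1/2})_j$ and $\zeta=(z_k^{1/2})_k$ are contractions, and $\|r\|_p\le1$. We have $Y=r\,\mathcal T(r^*\zeta)$, where $\mathcal T$ is the upper triangular truncation. This gives (i). Since $\sum_k\tau(z_ky_kZy_k)=\tau(ZYY^*)\le\|Z\|_2\|Y\|_4^2$, part (ii) follows from \eqref{dual}.

For (iii), take $\eta$ and $\pq$ as in Lemma \ref{au}(i). Part (ii) gives $\|(f_ky_k)_k\|_*^2\lesssim\eta+\|\pq\|_2\lesssim\eta^{1/2}$. By the Cauchy--Schwarz inequality,
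\[
\Big(\sum_k\|f_k\,dy_k\|_1\Big)^2\le\sum_k\tau(f_k^*f_k\,dy_k)\lesssim\eta .\qedhere
\]
\end{proof}

\begin{lemma}\label{cyclic}
Let $Q,Q',R$ be as in Proposition \ref{large}, and suppose that $\alpha^Q=\beta^Q=\mathrm{id}$. Put
\[
\Gamma(x,y)=A_Q(x,y)-A_Q(\E^\alpha_{Q'}x,\E^\beta_{Q'}y).
\]
If $(x_k)$ and $(y_k)$ are normalized increasing, then $\|(\Gamma(x_k,y_k))_k\|_*\lesssim\delta(R)^c$.
\end{lemma}

\begin{proof}
In this proof a quantity is called \emph{small} if it is at most $C\delta(R)^c$.

We have $A_Q=A_N$ whenever $Q\mid N$. The spectra of $X-\E^\alpha_{Q'}X$ and $Y-\E^\beta_{Q'}Y$ consist of finitely many fractions with denominators larger than $R$. So Theorem \ref{weyl}, with $N$ large, gives
\begin{equation}\label{single}
\|\Gamma(X,Y)\|_2\lesssim\delta(R)^c[X][Y]\qquad\text{for all matrices $X,Y$ over }\D .
\end{equation}

Write $\Gamma(x,y)=\sum_{n,m\in\Z/Q\Z}\kappa(n,m)\alpha^n(x)\beta^m(y)$, where $\kappa$ is the natural difference of two probability measures. Let $\mu$ be the law of $\pm P(n)$ modulo $Q$, with $n$ and the sign uniform. Let $\mu'$ be the uniform measure on $Q'\Z/Q\Z$, and put $\nu=\frac12(\mu+\mu*\mu')$. Then $\nu$ is a symmetric probability measure, and
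\[
\sum_m|\kappa(n,m)|\le\frac2Q,\qquad\sum_n|\kappa(n,m)|\le4\nu(m).
\]
Put $S=\sum_m\nu(m)\beta^m$. By the bound for Gauss sums, $|\hat\nu|\lesssim q^{-1/2}$ at fractions with reduced denominator $q$. Hence $\sum_\rho|\hat\nu(\rho)|^5\lesssim1$ and $\nu^{*5}\lesssim1/Q$. It follows that
\begin{equation}\label{five}
S^5G\le C\,\E^\beta_1G\qquad\text{for all }G\ge0 .
\end{equation}

\emph{Step 1: a fixed first argument.} Let $\|X\|_2,\|X\|_\infty\le1$ and $F_k=\Gamma(X,y_k)$. We claim that $\|F\|_*$ is small. Put $G_k=F_k^*F_k$, so that $0\le G_k\le4$.

Let $z_k\ge0$ be $\beta$-invariant with $\sum_kz_k\le1$. Then $\sum_k\tau(z_kG_k)=\|\Gamma(X,Y)\|_2^2$, where $Y$ is the row in Lemma \ref{incr}(i). By \eqref{dual} and \eqref{single}, $\m(\E^\beta_1G)$ is small. By \eqref{five}, $\m(S^5G)$ is small.

We remove the five factors $S$ one at a time, using two inequalities. First, let $H$ be one of the sequences $y$, $F$ or $S^rG$, $0\le r\le5$. Then for all contractions $f_k$,
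\begin{equation}\label{reg}
\sum_k\|f_k\,dH_k\|_1\lesssim\|f\|_*^{1/16},\qquad\text{and in particular}\quad\sum_k\|dH_k\|_1\lesssim1 .
\end{equation}
Indeed, $H/4$ is an absolutely convex combination of sequences of the form $(uy'_k)$ or $(y_k''uy_k')$, where $u$ is a fixed contraction and $y',y''$ are normalized increasing. So \eqref{reg} follows from the Leibniz rule and at most two applications of Lemma \ref{incr}(iii).

Second, for any bounded $f_k$,
\begin{equation}\label{cs}
\sum_k\sum_m\nu(m)\|f_k\,\beta^m(dH_k)\|_1\le\Big(\sum_k\|S(f_k^*f_k)\,dH_k\|_1\Big)^{1/2}\Big(\sum_k\|dH_k\|_1\Big)^{1/2}.
\end{equation}
This follows from the Cauchy--Schwarz inequality, the symmetry of $\nu$, and the inequalities $\|fh\|_1^2\le\tau(f^*f|h^*|)\|h\|_1$ and $\tau(Z|h^*|)\le\|Zh\|_1$ for $Z\ge0$.

Suppose that $f$ is bounded by a constant and that $\m(S(f^*f))$ is small. Then $\|S(f^*f)\|_*$ is small as well. By \eqref{reg}, the left side of \eqref{cs} is then small, and this remains true with $f_{k-1}$ in place of $f_k$.

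Now let $1\le r\le4$, and assume that $\m(S^{r+1}G)$ is small. Take $f=S^rG$ and $H=S^{r-1}G$. Then $S(f^*f)\le4S^{r+1}G$ and $df_k=S(dH_k)$. By the previous paragraph and \eqref{sob}, $\|f\|_*$ is small. Since $f_k\le\eta+f_k^2/\eta$ for every $\eta>0$, so is $\m(S^rG)$. After four such steps we find that $\m(SG)$ is small.

Next take $f=F$ and $H=y$. We have $\|f_k\,dF_k^*\|_1\le4\sum_m\nu(m)\|f_k\beta^m(dy_k)\|_1$, and likewise with $f_{k-1}$. Hence \eqref{sob}, applied to $F^*$, shows that $\|F^*\|_*$ is small. Finally, \eqref{reg} with $f=F^*/2$ and $H=F$, together with \eqref{sob}, shows that $\|F\|_*$ is small. This proves the claim. By passing to a matrix algebra, we see that it also holds when $X$ is a column.

\emph{Step 2: both arguments vary.} Put $W_{j,k}=\Gamma(x_j+x_{j-1},y_k)$. Telescoping in the first argument gives
\[
|\Gamma(x_k,y_k)|^2=\sum_{j\le k}\Re\big(W_{j,k}^*\,\Gamma(dx_j,y_k)\big).
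\]
For $h\ge0$ and $\lambda>0$ we have $\pm2\Re(W^*hv)\le\lambda W^*hW+\lambda^{-1}v^*hv$. Apply this with $h=\alpha^n(dx_j)$ and $v=\beta^m(y_k)$, and put $z_j=\E_1^\alpha(dx_j)$. Since the $z_j$ are $\alpha$-invariant, we obtain
\begin{equation}\label{two}
|\Gamma(x_k,y_k)|^2\le\lambda\sum_jW_{j,k}^*z_jW_{j,k}+\lambda^{-1}=\lambda|\Gamma(X,y_k)|^2+\lambda^{-1},
\end{equation}
where $X$ is the column $(z_j^{1/2}(x_j+x_{j-1}))_j$. By Lemma \ref{incr}(i), $\|X\|_2+\|X\|_8\lesssim1$.

For $L\ge1$, write $X=X'+X''$ with $X'=X1_{[0,L]}(|X|)$. Then $\|X''\|_4\lesssim1/L$. Step 1 applied to $X'$ and Lemma \ref{incr}(ii) applied to $|X''|^2$ give
\[
\|(\Gamma(X,y_k))_k\|_*\lesssim L\,\delta(R)^c+1/L .
\]
Optimize first in $L$, and then in $\lambda$ in \eqref{two}.
\end{proof}

\subsection{Approximation by increasing sequences}
The next lemma plays the role of L\'epingle's inequality. The splitting of a martingale into a uniformly small part and a part of bounded variation goes back to \cite{PX88}. The truncation we use for it is an operator form of the one underlying truncated variation \cite{Lo}.

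\begin{lemma}\label{approx}
Let $\gamma$ be a trace-preserving automorphism, and let $x=x^*$ satisfy $\|x\|_2,\|x\|_\infty\le1$. Let $\phi$ be $w$ or $\tilde w$, let $L_1\ge1$ and $L_{k+1}\ge2L_k$, and put
\[
x_k=\frac1{L_k}\sum_j\phi(j/L_k)\gamma^jx,\qquad1\le k\le K .
\]
For every $0<\epsilon<1$ there are $0<\lambda\lesssim\epsilon^{-7}$ and normalized increasing sequences $x',x''$ such that $r_k=x_k-\lambda(x_k'-x_k'')$ satisfies $\sup_k\|r_k\|_\infty\lesssim1$ and $\|r\|_*\lesssim\epsilon$.
\end{lemma}

\begin{proof}
We first construct self-adjoint $\tilde x_k$ and positive $v_k$ such that, with $V=\sum_kv_k$,
\begin{equation}\label{bv}
\|x_k-\tilde x_k\|_\infty\lesssim\epsilon,\qquad-v_k\le d\tilde x_k\le v_k,\qquad\|V\|_1+\|V\|_2\lesssim1/\epsilon .
\end{equation}
The existence of such an approximation is preserved under adding two sequences, passing to a subsequence, reversing the order, and applying a positive unital trace-preserving map.

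Consider first a self-adjoint martingale $(Z_n)$ whose $L_2$ and $L_\infty$ norms are at most $1$. Starting from $s_0=0$, put $h_n=s_{n-1}+dZ_n$. Let $s_n$ be the image of $h_n$ under the function $t\mapsto\max(-\epsilon,\min(t,\epsilon))$. Then $\tilde Z_n=Z_n-s_n$ is within $\epsilon$ of $Z_n$, and $d\tilde Z_n=h_n-s_n$. By functional calculus, $2\epsilon|h_n-s_n|\le h_n^2-s_n^2$. Expanding $h_n^2$ and summing, we get
\[
2\epsilon\sum_n|d\tilde Z_n|\le\sum_n(s_{n-1}\,dZ_n+dZ_n\,s_{n-1})+\sum_n(dZ_n)^2 .
\]
The first sum on the right consists of martingale differences. It has trace $0$ and $L_2$ norm at most $2\epsilon$. The second sum has trace at most $1$. It also has $L_2$ norm at most $3$, because $(dZ_n)^2=d(Z^2)_n-Z_{n-1}\,dZ_n-dZ_n\,Z_{n-1}$. So \eqref{bv} holds for martingales.

Next let $n_k=\lfloor\log_2L_k\rfloor$, and give $I=\{0,\dots,2^{n_K}-1\}$ the uniform probability measure. In $\ell_\infty(I)\otimes\N$ consider $Z(i)=\gamma^ix$, and let $E_n$ average over the dyadic intervals of length $2^n$. The map $f\mapsto|I|^{-1}\sum_i\gamma^{-i}f(i)$ is positive, unital and trace-preserving. It sends $E_nZ$ to the Fej\'er mean
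\[
F_n=4^{-n}\sum_{0\le i,j<2^n}\gamma^{i-j}x .
\]
Hence \eqref{bv} holds for the sequence $(F_{n_k})_k$.

The difference $b_k=x_k-F_{n_k}$ is given by a multiplier $\varphi_k$ which satisfies, for $|\xi|\le\frac12$,
\[
|\varphi_k(\xi)|+|\xi\varphi_k'(\xi)|\lesssim\min\big(L_k|\xi|,(L_k|\xi|)^{-1}\big)+L_k^{-1}.
\]
By Lemma \ref{mik}, the sums $\sum_k\pm b_k$ are bounded in $L_2$ and in $L_4$. Averaging their squares over the signs shows that $\sum_kb_k^2$ is bounded in $L_1$ and in $L_2$. Put $\tilde b_k=b_k1_{(\epsilon,\infty)}(|b_k|)$. Then $|\tilde b_k|\le b_k^2/\epsilon$, so \eqref{bv} holds for $(b_k)$ with $v_k=|\tilde b_k|+|\tilde b_{k-1}|$. This proves \eqref{bv} for $(x_k)$.

Now take $\lambda=C\epsilon^{-7}$, with $C$ so large that $\lambda\ge\tau(V)$. Put $\pq=1_{(\lambda,\infty)}(V)$ and $\pe=1-\pq$. The two sequences
\[
x_k',\,x_k''=\frac1{2\lambda}\sum_{j\le k}\pe(v_j\pm d\tilde x_j)\pe
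\]
are normalized increasing, and $r_k=(x_k-\tilde x_k)+\tilde x_k\pq+\pq\tilde x_k\pe$. The $\tilde x_k$ are uniformly bounded, so $\|(\tilde x_k\pq)_k\|_*^2\lesssim\tau(\pq)\lesssim\epsilon^6$. By \eqref{sob} and the Cauchy--Schwarz inequality,
\[
\|(\pq\tilde x_k)_k\|_*^2\lesssim\sum_k\|\pq\,d\tilde x_k\|_1\le\tau(\pq V)^{1/2}\tau(V)^{1/2}\le\lambda^{-1/2}\|V\|_2\|V\|_1^{1/2}\lesssim\epsilon^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Put $x_k=U_k^Qx$ and $y_k=V_k^Qy$. Since $w$ is smooth, we have in operator norm
\[
\alpha^{Qi}x_k=x_k+O(Q|i|/N),\qquad U_k^{Q'}x=\frac{Q'}Q\sum_{0\le i<Q/Q'}\alpha^{Q'i}x_k+O(Q/N).
\]
The same estimates hold for $y$ and $\beta$.

Let $\mathcal M=\ell_\infty((\Z/Q\Z)^2)\otimes\N$, with the uniform probability measure on the first factor. Let $\tilde\alpha,\tilde\beta$ be the two coordinate shifts of $\mathcal M$, and let $\Gamma$ be the operator of Lemma \ref{cyclic} for these shifts. Define $\iota:\N\to\mathcal M$ by
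\[
\iota(z)(s,t)=\alpha^s\beta^tz,\qquad0\le s,t<Q .
\]
This is a unital trace-preserving $*$-homomorphism. It has a positive unital trace-preserving left inverse, so it preserves $\|\cdot\|_*$. For $|n|\lesssim Q^2$, the estimates above give
\[
\tilde\alpha^n\iota(x_k)=\iota(\alpha^nx_k)+O(Q^2/N),\qquad\tilde\beta^n\iota(y_k)=\iota(\beta^ny_k)+O(Q^2/N).
\]
Therefore, in operator norm,
\[
\iota(T_k^Q-T_k^{Q'})=\Gamma(\iota x_k,\iota y_k)+O(Q^2/N).
\]
The error is $O(\delta(R))$, because $N\ge Q^{10}$ and $Q\ge\lfloor R\rfloor$.

Apply Lemma \ref{approx} to $(y_k)$ with parameter $\epsilon$, and to $(x_k)$ with parameter $\epsilon^{32}$. Omitting $\iota$, we write the resulting decompositions as $y_k=\lambda(y'_k-y''_k)+r_k$ and $x_k=\lambda'(x_k'-x_k'')+r_k'$. Then
\[
\Gamma(x_k,y_k)=\Gamma(x_k,r_k)+\lambda\,\Gamma(r_k',y_k'-y_k'')+\lambda\lambda'\,\Gamma(x_k'-x_k'',y_k'-y_k'').
\]
In the seminorm $\|\cdot\|_*$, the first term is $O(\epsilon)$. The second is $O(\epsilon^{-7}\epsilon^8)$ by Lemma \ref{incr}(iii). The third is $O(\epsilon^{-231}\delta(R)^c)$ by Lemma \ref{cyclic}. Choose $\epsilon$ to be a small power of $\delta(R)$.
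\end{proof}

\section{Proof of the main result}\label{smain}

\subsection{Approximation on the major arcs}
We keep the weight $w$ of Section \ref{smax} and put
\[
A_N^w(x,y)=\frac1N\sum_nw(n/N)\,\alpha^n(x)\beta^{P(n)}(y).
\]
By summation by parts, $A_N^w$ is a combination of the averages $A_{N'}$, $cN\le N'\le N$, with bounded total weight. So Theorem \ref{weyl} holds for $A_N^w$ as well.

From now on $N=2^k$ with $k\ge2^{l_0}$, and $l=l(k)$ is defined by $2^l\le k<2^{l+1}$. Thus $\frac12N^{1/200}\le D_l\le N^{1/100}$. For $u\in X_l$ and $v\in Y_l$, let $B(u,v)$ be the mean of the periodic sequence $n\mapsto\pi_n(u)\pi_{P(n)}(v)$. That is,
\[
B(u,v)=\sum_{\rho,\rho'\in\Sigma_l}S(\rho,\rho')\,u_\rho v_{\rho'},
\]
where $S(\rho,\rho')$ is the mean of $n\mapsto e(n\rho+P(n)\rho')$. By Lemma \ref{iw}(i), $\|B(u,v)\|_2\le\|u\|_4\|v\|_4$. Put
\[
M_k(u,v)=\int w(t)\,B(\sigma_{Nt}u,\sigma_{aN^2t^2}v)\,dt .
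\]

\begin{lemma}\label{major}
Let $u\in X_l$ and $v\in Y_l$.

{\rm(i)} Let $R\le R_l$. Suppose that $u_\rho=0$ for all $\rho$ with denominator at most $R$, or that the same holds for $v$. Then $B(u,v)$ satisfies the bound \eqref{gain}, with $u,v$ in place of $x,y$.

{\rm(ii)} If $u$ has width $N^{-3/4}$ and $v$ has width $N^{-7/4}$, then
\[
\|A_N^w(u,v)-M_k(u,v)\|_2\lesssim N^{-1/2}\|u\|_4\|v\|_4 .
\]
\end{lemma}

\begin{proof}
Write $D=D_l$. There are at most $D^4$ pairs $(\rho,\rho')$. For each of them,
\[
\alpha^n(u_\rho)\beta^{P(n)}(v_{\rho'})=e(n\rho+P(n)\rho')\,\sigma_n(u_\rho)\sigma_{P(n)}(v_{\rho'}),
\]
and the scalar factor has period at most $D^2$.

(i) Let $L=D^7$. By \eqref{bern},
\[
\|A_L(u,v)-B(u,v)\|_2\lesssim D^4(D^2/L+L^2\varepsilon_l)\|u\|_4\|v\|_4\lesssim D^{-1}\|u\|_4\|v\|_4 .
\]
If $\xi$ lies in the spectrum of the element in the hypothesis and $q\le R$, then $\|q\xi\|\ge1/D-R\varepsilon_l>R/L$. So Theorem \ref{weyl} applies to $A_L(u,v)$.

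(ii) Let $\|u\|_4=\|v\|_4=1$. By \eqref{bern}, replacing $\sigma_{P(n)}$ by $\sigma_{an^2}$ costs $O(N^{-3/4})$. Also by \eqref{bern}, the $L_2$-valued function $t\mapsto w(t/N)\sigma_t(u_\rho)\sigma_{at^2}(v_{\rho'})$ has Lipschitz constant $O(N^{-3/4})$. Sum over each period of the scalar factor and compare with the integral. The total error is $O(D^6N^{-3/4})=O(N^{-1/2})$.
\end{proof}

Define
\[
f_k=\int w(t)\sigma_{Nt}\,dt\quad\text{on }X_l,\qquad g_k=\int w(t)\sigma_{aN^2t^2}\,dt\quad\text{on }Y_l .
\]
Their multipliers are $\hat w(N(\xi-\rho))$ and $\hat{\tilde w}(N^2(\eta-\rho))$. Put $C_k(u,v)=M_k(u,v)-B(f_ku,g_kv)$. Then
\begin{equation}\label{cov}
C_k(u,v)=\frac12\iint w(t)w(t')\,B\big((\sigma_{Nt}-\sigma_{Nt'})u,\ (\sigma_{aN^2t^2}-\sigma_{aN^2t'^2})v\big)\,dt\,dt' .
\end{equation}
Fix self-adjoint $x,y$ whose $L_2$ and $L_\infty$ norms are at most $1$. With $s_k=\lfloor k/4\rfloor$, put
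\[
x^{(k)}=\Pi_l[\psi(2^{k-s_k}\cdot)]x,\qquad y^{(k)}=\Pi_l[\psi(2^{2k-s_k}\cdot)]y .
\]
These elements have the widths required in Lemma \ref{major}(ii). By Lemma \ref{iw}, $[x^{(k)}]$ and $[y^{(k)}]$ are at most $e^{C\sqrt l}$.

\begin{lemma}\label{square}
We have $\sum_k\|C_k(x^{(k)},y^{(k)})\|_2^2<\infty$.
\end{lemma}

\begin{proof}
Let $\chi=\psi-\psi(2\,\cdot)$ and $\Pi_{l_0-1}=0$. For $l_0\le j\le l(k)$ and integers $s\le s_k$, put
\[
x_{k,j,s}=(\Pi_j-\Pi_{j-1})[\chi(2^{k-s}\cdot)]x,\qquad y_{k,j,s}=(\Pi_j-\Pi_{j-1})[\chi(2^{2k-s}\cdot)]y .
\]
For all other indices let these elements be $0$. By Lemma \ref{iw}(ii) and \eqref{cotype},
\begin{equation}\label{lp}
\sum_k\big(\Phi(x_{k,j,s})+\Phi(y_{k,j,s})\big)\le e^{C\sqrt j}.
\end{equation}
By \eqref{cov} and \eqref{bern}, the parts of $x^{(k)}$ and $y^{(k)}$ of very small width contribute arbitrarily little to $C_k$. Hence
\[
C_k(x^{(k)},y^{(k)})=\sum_{j,j',s,s'}C_k(x_{k,j,s},y_{k,j',s'}).
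\]

Fix $u=x_{k,j,s}$ and $v=y_{k,j',s'}$, and let $J=\max(j,j')$. We claim that
\begin{equation}\label{three}
\|C_k(u,v)\|_2\lesssim\min\big\{2^{\min(s,s',0)},\ \delta(R_{J-1})^c,\ \delta(2^{\max(s,s')})^c\big\}\,(\Phi(u)+\Phi(v))^{1/2}.
\end{equation}
Note that $\|u\|_4\|v\|_4\le(\Phi(u)+\Phi(v))^{1/2}$. The first bound follows from \eqref{cov} and \eqref{bern}. The second is trivial for $J=l_0$. For $J>l_0$ it follows from Lemma \ref{major}(i), because the denominators in $\Sigma_J\setminus\Sigma_{J-1}$ exceed $R_{J-1}$.

For the third bound, suppose that $s\ge s'$ and that $s$ is large. A point of $\spec_\alpha(u)$ has the form $\xi=\rho+\theta$, with $\rho\in\Sigma_l$ and $2^{s-2}\le N|\theta|\le2^s$. Let $q\le R:=2^{s-3}$. If $q\rho=0$, then $\|q\xi\|=q|\theta|>R/N$. Otherwise $\|q\xi\|\ge1/D_l-N^{-1/2}>R/N$. So $M_k(u,v)$ obeys the third bound by Lemma \ref{major}(ii) and Theorem \ref{weyl}. The term $B(f_ku,g_kv)$ obeys it too, since $\hat w$ is a Schwartz function and hence $\|f_ku\|_4\lesssim2^{-s}\|u\|_4$. The case $s'>s$ is the same, with $N^2$ in place of $N$. This proves \eqref{three}.

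Take the geometric mean of the three bounds. By Minkowski's inequality and \eqref{lp}, the square root of the sum in the lemma is at most
\[
C\sum_{j,j'}e^{C\sqrt J}\delta(R_{J-1})^c\sum_{s,s'\in\Z}2^{\min(s,s',0)/3}\,\delta(2^{\max(s,s')})^c<\infty .\qedhere
\]
\end{proof}

We write $F_k\approx F_k'$ if $\|(F_k-F_k')_{k\ge K}\|_*\to0$ as $K\to\infty$. This holds in particular when $\sum_k\|F_k-F_k'\|_2^2<\infty$.

\begin{lemma}\label{block}
We have $B(f_kx^{(k)},g_ky^{(k)})\approx T_k^{Q_{l(k)}}$.
\end{lemma}

\begin{proof}
Put $x_l=\Pi_l[\psi(2\cdot/\varepsilon_l)]x$ and $x_l^\circ=\sum_{Q_l\rho=0}(x_l)_\rho$, and define $y_l,y_l^\circ$ likewise. By Poisson summation, $U_k^Q$ has the multiplier $\sum_{i\in\Z}\hat w(N(\xi-i/Q))$. Consider the elements
\[
f_k(x_l-x^{(k)})\qquad\text{and}\qquad f_kx_l^\circ-U_k^{Q_l}x .
\]
By the rapid decay of $\hat w$, their $L_2$ norms are $O(N^{-10})$. Their $L_6$ norms are at most $e^{C\sqrt l}$, so their $L_4$ norms are $O(1/N)$. The same holds for $y$. Moreover, \eqref{bern} gives
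\[
\|(B-A_{Q_l})(f_kx_l^\circ,g_ky_l^\circ)\|_2\le Q_l^2\varepsilon_le^{C\sqrt l}\lesssim N^{-c}.
\]
Thus
\[
B(f_kx^{(k)},g_ky^{(k)})\approx B(f_kx_l,g_ky_l),\qquad B(f_kx_l^\circ,g_ky_l^\circ)\approx T_k^{Q_l}.
\]
It remains to prove that $B(f_ku,g_kv)\approx0$ when $(u,v)$ is $(x_l-x_l^\circ,\,y_l)$ or $(x_l^\circ,\,y_l-y_l^\circ)$. In both cases Lemma \ref{major}(i) applies with $R=2^{l/2}$.

We use the bilinear Rademacher--Menshov argument of \cite{KMT}. Fix $l$. For a dyadic interval of integers $I=[k_1,k_2]\subset[2^l,2^{l+1})$, put $f_I=f_{k_2}-f_{k_1-1}$, with $f_{2^l-1}$ read as $0$. Define $g_I$ likewise. Each $f_k$ is a sum of at most $l+1$ of the $f_I$, and similarly for $g_k$. Therefore
\[
|B(f_ku,g_kv)|^2\le(l+1)^2\sum_{I,I'}|B(f_Iu,g_{I'}v)|^2,\qquad2^l\le k<2^{l+1}.
\]
Fix the lengths of $I$ and $I'$. The trace of the corresponding part of the sum is the mean of
\[
\Big\|B\Big(\sum_I\pm f_Iu,\ \sum_{I'}\pm g_{I'}v\Big)\Big\|_2^2
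\]
over independent signs. The multipliers $\sum_I\pm f_I$ and $\sum_{I'}\pm g_{I'}$ have bounded Mikhlin norms. So Lemmas \ref{mik}, \ref{iw} and \ref{major}(i) give
\[
\big\|(B(f_ku,g_kv))_{2^l\le k<2^{l+1}}\big\|_*^2\lesssim l^4e^{C\sqrt l}\delta(2^{l/2})^c\lesssim e^{-cl/\log l}.
\]
This is summable in $l$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
(i) Convergence in $L_2$ and the formula for $\Lambda=\Lambda(x,y)$ are contained in Corollary \ref{mean}. For almost uniform convergence, by bilinearity we may take $x,y$ self-adjoint and normalized as above.

The spectra of $x-x^{(k)}$ and $y-y^{(k)}$ avoid $\MM(R_l,N)$ and $\MM(R_l,N^2)$ respectively. By Theorem \ref{weyl},
\[
\|A_N^w(x,y)-A_N^w(x^{(k)},y^{(k)})\|_2\lesssim e^{C\sqrt l}\delta(R_l)^c\lesssim1/k .
\]
Together with Lemmas \ref{major}(ii), \ref{square} and \ref{block}, this gives
\[
A_{2^k}^w(x,y)\approx M_k(x^{(k)},y^{(k)})\approx B(f_kx^{(k)},g_ky^{(k)})\approx T_k^{Q_{l(k)}} .
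\]

Fix $J\ge l_0$. For $k\ge2^J$ we have
\[
T_k^{Q_{l(k)}}=T_k^{Q_J}+\sum_{j>J}1_{k\ge2^j}\big(T_k^{Q_j}-T_k^{Q_{j-1}}\big).
\]
If $k\ge2^j$, then $2^k\ge Q_j^{10}$. So by Proposition \ref{large}, the $j$th term has seminorm $O(\delta(2^{(j-1)/2})^c)=O(e^{-cj/\log j})$.

For fixed $Q$, the ordinary ergodic averages of $x\in L_4(\N)$ under $\alpha^Q$ converge almost uniformly \cite[Section 6]{JX}. By summation by parts and Lemma \ref{au}(ii), $U_k^Qx\approx\E_Q^\alpha x$. Similarly $V_k^Qy\approx\E_Q^\beta y$. The identity $u_kv_k-uv=u_k(v_k-v)+(u_k-u)v$ then shows that $T_k^Q\approx\Lambda_Q(x,y)$. Consequently
\[
\limsup_{K\to\infty}\big\|(A^w_{2^k}(x,y)-\Lambda)_{k\ge K}\big\|_*\lesssim\|\Lambda_{Q_J}(x,y)-\Lambda\|_2+\sum_{j>J}e^{-cj/\log j}.
\]
Letting $J\to\infty$ and using Corollary \ref{mean}, we obtain $A^w_{2^k}(x,y)\approx\Lambda$ for every weight $w$.

Given $\epsilon>0$, choose finitely many weights $w_i$ such that each function $\theta^{-1}1_{[0,\theta]}$, $\frac12\le\theta\le1$, is within $\epsilon$ of some $w_i$ in $L_1(0,1)$. If $M$ is large and $2^{k-1}<M\le2^k$, then
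\[
\|A_M(x,y)-A_{2^k}^{w_i}(x,y)\|_\infty\le2\epsilon\qquad\text{for some }i .
\]
Hence $\limsup_K\|(A_M(x,y)-\Lambda)_{M\ge K}\|_*\le2\epsilon$. Since $\epsilon$ is arbitrary, Lemma \ref{au}(ii) gives almost uniform convergence.

(ii) Convergence in $L_r$ follows from (i) by density and interpolation, since $\|A_N(x,y)\|_r\le\|x\|_p\|y\|_q$. We use the maximal inequality for ergodic averages on $L_{p/2}$ \cite{JX}, and the one for polynomial averages on $L_{q/2}$ \cite[Theorem 1.1]{HLRW}. They provide positive $Z,Z'$ with $\|Z\|_{p/2}\le C_p\|x\|_p^2$ and $\|Z'\|_{q/2}\le C_q\|y\|_q^2$ such that, for all $N$,
\[
\frac1N\sum_{n=1}^N\alpha^n(xx^*)\le Z,\qquad\frac1N\sum_{n=1}^N\beta^{P(n)}(y^*y)\le Z' .
\]
Let $\pe=1_{[0,\eta]}(Z)\wedge1_{[0,\eta]}(Z')$. Writing $A_N(x,y)$ as a row times a column, we see that $\|\pe A_N(x,y)\pe\|_\infty\le\eta$ for all $N$. We may rescale so that $\|x\|_p=\|y\|_q$. Then $\tau(1-\pe)\le\eta$ whenever $\|x\|_p\|y\|_q$ is small enough in terms of $\eta$.

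Now let $x,y$ be arbitrary, and approximate them by $x_i,y_i\in\D$. If the approximation is fast enough, the last statement applies to $(x-x_i,y)$ and to $(x_i,y-y_i)$ with $\eta=2^{-i}\epsilon$. Intersect the resulting projections with those given by (i) for the pairs $(x_i,y_i)$. We obtain a projection $\pe$ with $\tau(1-\pe)\lesssim\epsilon$ such that $\pe A_N(x,y)\pe$ is Cauchy in $\N$. Its limit is the compression by $\pe$ of the limit in $L_r$. \qed

\subsection{Proof of Corollary \ref{rec}}
Let $\eta>0$. The conditional expectations $\E^\gamma_Q$ increase with respect to divisibility. So there is $q$ such that $\|\E^\gamma_Qx-\E^\gamma_qx\|_2\le\eta$ for all multiples $Q$ of $q$. Put $z=\E_q^\gamma x$, and apply Theorem \ref{main} with $\alpha=\gamma^q$, $\beta=\gamma^{q^2}$ and $P(n)=n^2$. Every $\Lambda_Q(x,x)$ is within $2\eta\|x\|_\infty$ of $z^2$ in $L_2$. Also $\tau(xz^2)=\tau(z^3)\ge\tau(x)^3$. Therefore
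\[
\lim_N\frac1N\sum_{n=1}^N\Re\,\tau\big(x\,\gamma^{qn}(x)\,\gamma^{(qn)^2}(x)\big)\ge\tau(x)^3-2\eta\|x\|_\infty^2 .
\]
The terms are bounded, so the corollary follows on taking $\eta$ small. \qed

\section{Divergence in higher degrees}\label{scounter}

As in \cite[Section 2.1]{AET}, we prescribe a correlation sequence by means of relations in a group. Call a sequence $(c_n)_{n\in S}$ in an abelian group \emph{Sidon} if $c_{n_1}+c_{n_2}=c_{n_3}+c_{n_4}$ implies $\{n_1,n_2\}=\{n_3,n_4\}$.

\begin{lemma}\label{sidon}
If $d,d'\ge10$, then $(n^d)$ and $(n^{d'})$ are both Sidon on some set $S_0$ of positive integers with positive lower density.
\end{lemma}

\begin{proof}
By Salberger's theorem on diagonal surfaces \cite{Sa}, the equation $n_1^d+n_2^d=n_3^d+n_4^d$ has $O_{d,\epsilon}(B^{3/\sqrt d+\epsilon})$ primitive solutions in $[1,B]^4$ with $\{n_1,n_2\}\ne\{n_3,n_4\}$. Let $H$ be the set of the largest coordinates of all such solutions, for both exponents. Then $1\notin H$, and $\sum_{h\in H}1/h<\infty$ because $3/\sqrt{10}<1$.

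Let $S_0$ consist of the positive integers with no divisor in $H$. Both sequences are Sidon on $S_0$. For a finite set $H'\subset H$, the integers with no divisor in $H'$ have density at least $\prod_{h\in H'}(1-1/h)$, by the Heilbronn--Rohrbach inequality \cite[Chapter V]{HR}. The multiples of the other elements of $H$ have upper density at most $\sum_{h\in H\setminus H'}1/h$. So $S_0$ has lower density at least $\prod_{h\in H}(1-1/h)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Choose $S\subset S_0$ with lower density zero and positive upper density. Put $a_n=(n^d,0)$ and $b_n=(0,n^{d'})$ in $\Z^2$. The sequences $(a_n)$, $(b_n)$ and $(b_n-a_n)$ are Sidon on $S$. Define the group
\[
G=\big\langle U_g,V_g,W_g\ \ (g\in\Z^2)\ \big|\ U_gV_{g+a_n}W_{g+b_n}=1\ \ (g\in\Z^2,\ n\in S)\big\rangle .
\]
Make each $2$-cell of its presentation complex a Euclidean equilateral triangle of side $1$. The link of the vertex is the disjoint union of three bipartite graphs on $\Z^2\sqcup\Z^2$. In these graphs $g$ is joined to $g+c_n$ for $n\in S$, where $c$ is $a$, $b-a$ or $b$ respectively. By the Sidon property, the link has no cycle with fewer than six edges. Each edge has length $\pi/3$. By the link condition and the Cartan--Hadamard theorem \cite[Chapters II.4 and II.5]{BH}, the universal cover is CAT(0).

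Suppose that $U_0V_{a_n}W_{b_n}=1$ for some $n\ge1$. This word traces a geodesic triangle with sides $1$ in the universal cover, so its angles are at most $\pi/3$. Hence the end of $U_0$ and the start of $V_{a_n}$ are adjacent in the link. This means that $a_n=a_m$ for some $m\in S$, and so $n\in S$.

Let $\N$ be the group von Neumann algebra of $G$, with its canonical trace. Let $\alpha,\beta$ be the automorphisms induced by the two coordinate shifts of $\Z^2$. We have shown that
\[
\tau\big(U_0\,\alpha^{n^d}(V_0)\,\beta^{n^{d'}}(W_0)\big)=1_S(n).
\]
The Ces\`aro means of $1_S$ diverge, which proves the first claim with $x=V_0$ and $y=W_0$. For the second, repeat the construction over $\Z$ with $a_n=n^d$ and $b_n=2n^d$.
\end{proof}

\end{document}
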